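\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mf}[1]{\mathfrak{#1}}
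\newcommand{\mb}[1]{\mathbf{#1}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\title[Hodge loci and flat subgroup schemes]{Unlikely intersections of Hodge loci with flat subgroup schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth projective family and a semiabelian scheme over the same curve, defined over $\Qbar$, and a section of the semiabelian scheme that generates its generic fiber. We prove that there are only finitely many points of the curve at which the first family acquires a new algebraic cycle and the section falls into a flat subgroup scheme of positive codimension. The projective family is arbitrary: it need not come from a Shimura variety, and nothing is assumed about its monodromy or its degenerations. The proof is $p$-adic and uses neither point counting nor isogeny estimates.
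\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth irreducible curve over $\Qbar\subseteq\C$ and let $\cX\to C$ be a smooth projective morphism. By a \emph{cycle class} on a fiber $\cX_c$ we mean an element of $H^{2i}(\cX_c(\C),\Q(i))$ in the span of the algebraic cycles. If $\cX$ is an abelian scheme, we admit all Hodge classes as cycle classes. We call $c\in C(\Qbar)$ \emph{exceptional} if $\cX_c$ has a cycle class with infinite orbit under $\pi_1(C(\C),c)$. For instance, $c$ is exceptional if the Picard number of $\cX_c$ exceeds that of the geometric generic fiber. If $\cX$ is the fibered square of an abelian scheme, the points at which the endomorphism ring grows are exceptional.

Next, let $G\to C$ be a group scheme of one of the following types:
\begin{enumerate}
\item a non-isotrivial elliptic scheme;
\item a constant elliptic curve;
\item the multiplicative group $\Gm$.
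\end{enumerate}
We refer to these as cases (1), (2) and (3). We write $G$ additively and denote its endomorphism ring by $R$.

Barroero and Capuano \cite{BC17} took independent sections of two non-isogenous groups of this kind, one of them non-isotrivial, and proved that a relation can appear in both groups at only finitely many points. The Zilber--Pink conjecture, in the form given by Klingler \cite{Kli} for variations of mixed Hodge structure, predicts that one of the two relations may be replaced by any Hodge-theoretic condition. We prove this for the condition of being exceptional.

\begin{theorem}\label{main}
Let $\cX\to C$ and $G\to C$ be as above, defined over $\Qbar$, and let $P_1,\dots,P_n\in G(C)$ be independent over $R$. Then there are only finitely many exceptional $c\in C(\Qbar)$ for which
\[
a_1P_1(c)+\dots+a_nP_n(c)=0
\]
for some $(a_1,\dots,a_n)\in R^n\setminus\{0\}$.
\end{theorem}

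Here are two examples. Take any pencil $F_0+\lambda F_1=0$ of surfaces in $\mathbb{P}^3$ over $\Qbar$ with smooth generic member. There are only finitely many $\lambda_0$ at which the Picard number jumps and the point $(2,\sqrt{2(2-\lambda_0)})$ has finite order on $Y^2=X(X-1)(X-\lambda_0)$. Likewise, there are only finitely many $\lambda_0$ at which the Picard number jumps and $\lambda_0$, $\lambda_0-1$, $2$ are multiplicatively dependent. For a non-isotrivial pencil of quartics, each of these conditions taken alone has infinitely many solutions.

We now pass to semiabelian schemes. As in \cite{BC17}, a closed subgroup scheme is \emph{flat} if all its components dominate the base. We say that a section is \emph{generating} if it lies in no proper algebraic subgroup of the geometric generic fiber.

\begin{theorem}\label{scheme}
Let $\cX\to C$ be smooth and projective, let $\cG\to C$ be an extension of an abelian scheme by a torus, and let $P$ be a generating section of $\cG$, all defined over $\Qbar$. Then there are only finitely many exceptional $c$ such that $P(c)$ lies in a flat subgroup scheme of $\cG$ of positive codimension.
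\end{theorem}

For abelian schemes this has the following consequences. We write $\mathbb{A}_g$ for the moduli space of principally polarized abelian varieties of dimension $g$.

\begin{corollary}\label{corAg}
Let $G_0$ be a semiabelian variety and let $C\subseteq\mathbb{A}_g\times G_0$ be an irreducible curve, both over $\Qbar$. Suppose that the projection of $C$ to $G_0$ lies in no proper algebraic subgroup, and let $S$ be the smallest special subvariety containing its projection to $\mathbb{A}_g$. Then $C$ has finite intersection with the union of all $S'\times H$ of codimension at least $2$ in $S\times G_0$, where $S'\subseteq S$ is special and $H\ne G_0$ is an algebraic subgroup.
\end{corollary}

Thus the Zilber--Pink conjecture for a curve in $\mathbb{A}_g\times G_0$ is reduced to the conjecture for its image in $\mathbb{A}_g$. The next statement extends Theorem 1.2 of \cite{BC17} to all abelian schemes and to all subgroups of their fibers.

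\begin{corollary}\label{corPink}
Let $P$ be a generating section of an abelian scheme $\cA\to C$ and let $u_1,\dots,u_m\in\Gm(C)$ be multiplicatively independent, all over $\Qbar$. Then there are only finitely many $c$ such that $P(c)$ lies in a proper algebraic subgroup of $\cA_c$ and $u_1(c),\dots,u_m(c)$ are multiplicatively dependent.
\end{corollary}

Together with Maurin's theorem \cite{Mau}, this shows that Conjecture 6.1 of Pink \cite{Pink} holds for the curve $(P,u_1,\dots,u_m)$ in $\cA\times\Gm^m$ as soon as it holds for the curve $P$ in $\cA$.

The closest earlier results concern Shimura varieties. Relations at CM points were studied by Buium and Poonen \cite{BP}, Pila and Tsimerman \cite{PT17,PT22}, Barroero \cite{Bar} and Ferrigno \cite{Fer}; the last two also allow coefficients in the endomorphism ring of the CM fiber. The Zilber--Pink conjecture has recently been proved for curves in $\mathbb{A}_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pap}, and an announcement, without proof, for all mixed Shimura varieties is reported in \cite{Semi}. The proofs in \cite{OAI,Pap} bound the size of the new cycle by the isogeny estimates of Masser and W\"ustholz and then count rational points. No such estimate is known for, say, surfaces of degree five. For general variations of Hodge structure, the results of Baldi, Klingler and Ullmo \cite{BKU} concern components of positive dimension and do not apply to points.

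We do not prove the whole Zilber--Pink conjecture for curves. One of our two conditions must be a relation over the generic endomorphism ring. In particular, we say nothing about two simultaneous isogeny conditions, and we do not prove Pink's conjecture for non-flat subgroups of $\cA$ itself. Our results are not effective.

The proof runs as follows. By a theorem of Cadoret and Tamagawa \cite{CT}, we may suppose that $c$ has large degree. The relation among the $P_j(c)$ then forces some conjugate $x$ of $c$ to have generic reduction at one of three fixed primes. Using a Frobenius element or an element of inertia, we produce $N$ conjugates of $x$ which form a point of a fixed affinoid in $C^N$. The conjugates of the cycle, and those of the relation, are all obtained from a single vector by parallel transport. This gives $2N$ analytic equations in $N$ unknowns and a bounded number of parameters. For large $N$, a functional transcendence argument shows that such a system has only finitely many solutions of the kind we consider.

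Several of these ideas are borrowed. The use of a Frobenius element at more than one prime goes back to Hrushovski \cite{Hru}, and the argument with inertia to Boxall \cite{Box}. Arithmetic jets play a related role in \cite{BP} and in the recent works \cite{DP,DS} on constant abelian varieties. The $p$-adic description of jumping loci is that of Maulik and Poonen \cite{MP}, and the transfer between $p$-adic and complex period maps is in the spirit of Lawrence and Venkatesh \cite{LV}.

\section{Preliminaries}\label{prelim}

We keep the notation of Theorem \ref{main}. We may fix the codimension $i$ of the cycles. Let $\bH$ be the variation of Hodge structure of weight $0$ with fibers $H^{2i}(\cX_c(\C),\Q(i))$, and let $(\cH,\nabla,F^\bullet)$ be its de Rham realization.

We are free to replace $C$ by a finite cover of an open subset, and the $P_j$ by multiples. So we assume that $C$ is affine, with smooth completion $\overline C$, and has an \'etale map $z\colon C\to\mathbb{A}^1$. We also assume that the Zariski closure $\mb G$ of the monodromy group of $\bH$ is connected; it is semisimple by \cite[4.2.9]{Del71}. In case (1) we assume that $G$ is semistable over $\overline C$ and that the $P_j$ meet the identity component of every fiber. Everything, including the elements of $R$, is defined over a number field $k$.

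Let $\Lambda$ be the $R$-module generated by the $P_j$. Let $\Lambda_0$ be the submodule of constant sections in cases (2) and (3), and put $\Lambda_0=0$ in case (1). Both $\Lambda$ and $\Lambda/\Lambda_0$ are free over $\Z$. We say that $c$ \emph{satisfies a relation} if some non-zero element of $\Lambda$ vanishes at $c$. Such an element is not in $\Lambda_0$. Hence there are $m\ge1$ and $Q\in\Lambda$ with
\begin{equation}\label{prim}
mQ(c)\in\Lambda_0,\qquad Q\text{ primitive in }\Lambda/\Lambda_0.
\end{equation}

\begin{lemma}\label{degree}
For every $d$, there are only finitely many exceptional points of degree at most $d$ over $k$.
\end{lemma}

\begin{proof}
Consider an $\ell$-adic representation of the fundamental group of a curve over $k$ whose geometric image has perfect Lie algebra. By \cite[Theorem 1.1]{CT}, at all but finitely many points of degree at most $d$, the image of the Galois group of the point is open in the whole image. This applies to $\bH\otimes\Q_\ell$. A cycle class is fixed by an open subgroup of the Galois group (for Hodge classes on abelian varieties, see \cite{Del82}). So its monodromy orbit is finite whenever the Galois image is open.
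\end{proof}

Let $\cH^\flat$ be the largest $\nabla$-stable subbundle of $F^0\cH$. It is defined over $k$. We call $\bH^\flat\subseteq\bH_\C$ the corresponding local system.

\begin{lemma}\label{flat}
At every point of $C$ with values in an extension of $\C$, a $\mb G$-stable subspace of $F^0\cH$ lies in $\cH^\flat$. A rational class with infinite monodromy orbit does not lie in $\cH^\flat$.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.13]{Del87}, we have $\bH_\C=\bigoplus_j\mathbb{S}_j\otimes W_j$, where the $\mathbb{S}_j$ are complex variations of Hodge structure on pairwise non-isomorphic irreducible local systems and the $W_j$ are constant. Let $b_j$ be maximal with $F^{b_j}\mathbb{S}_j=\mathbb{S}_j$. A $\mb G$-stable subspace has the form $\bigoplus\mathbb{S}_j\otimes W_j'$, and it lies in $F^0$ exactly when $W'_j\subseteq F^{-b_j}W_j$ for all $j$. This gives the first claim. All the monodromy translates of a rational class in $\cH^\flat$ are Hodge classes. They lie in a lattice and have the same length for a polarization, so there are finitely many of them.
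\end{proof}

We also use the realizations of the $1$-motive $M=[\Lambda\to G]$ over $C$, see \cite[\S10]{Del74}. Its local system $\bM$ consists of the pairs $(\xi,Q)\in\Lie G\times\Lambda$ with $\exp\xi=Q$. It is an extension
\[
0\longrightarrow\bV\longrightarrow\bM\longrightarrow\Lambda\longrightarrow0,
\]
where $\bV$ is the system of periods of $G$. The de Rham realization $\cM$ is a flat bundle with regular singularities, defined over $k$. The subbundle $F^0\cM$ is the kernel of the projection $\cM\to\Lie G$, which is already surjective on $\bV\otimes\cO$. If $Q\in\Lambda$ vanishes at $c$, the resulting morphism $[\Z\to0]\to M_c$ gives a vector of $F^0\cM_c$ above $Q$. We call it the \emph{class of the relation}.

The extension attaches to each $a\in\Lambda_\C=\Lambda\otimes_\Z\C$ a class $[a]\in H^1(C(\C),\bV_\C)$. For a non-isotrivial elliptic scheme $E$ over any smooth complex variety $Y$, the map
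\begin{equation}\label{kummer}
E(Y)\otimes\C\longrightarrow H^1(Y(\C),\bV_\C)
\end{equation}
is injective. Indeed, it is defined over $\Z$, and a section with trivial integral class is infinitely divisible in the finitely generated group $E(Y)$.

Finally, we attach to $a=\sum a_jQ_j\in\Lambda_\C$ a rational section $\theta_a$ of $\Omega_C^{\otimes\nu}$. In cases (2) and (3) we take $\nu=1$ and $\theta_a=\sum a_jQ_j^*\omega$, where $\omega\ne0$ is an invariant differential on $G$. In case (1) we take $\nu=3$. Let $f$ and $\tau f$ be a local basis of periods, let $\xi_j$ be a logarithm of $Q_j$, and put
\[
\theta_a=\Big(\frac{d^2}{d\tau^2}\,\frac{\sum a_j\xi_j}{f}\Big)^2(d\tau)^3 .
\]
This equals $L(\sum a_j\xi_j)^2(dz)^3/w$, where $L$ is the monic Picard--Fuchs operator and $w$ is the Wronskian of the periods, so it is rational by \cite{Man}. It is compatible with base change, and isogenies change it by constant factors. If it vanishes, then $\sum a_j\xi_j$ is a constant combination of periods, so $[a]=0$ and $a=0$.

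In all cases $\Lambda^\flat=\{a\in\Lambda_\C:\theta_a=0\}$ is a subspace defined over $k$, and $\Lambda^\flat\cap\Lambda=\Lambda_0$.

\section{Functional transcendence and rigidity}

In this section and the next we work over $\C$. We put $\cO=\C[[u_1,\dots,u_s]]$ and denote its fraction field by $K$.

Let $Y$ be a smooth irreducible variety with a flat bundle with regular singularities, and suppose that the Zariski closure $\mb A$ of the monodromy group is connected. The Zariski closure of a horizontal leaf in the frame bundle is a principal $\mb A$-bundle $\Pi\to Y$ with a flat connection. We need a weak form of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, and we recall their argument.

\begin{lemma}\label{AS}
Suppose that $\mb A/[\mb A,\mb A]$ is a vector group. If $\gamma\in\Pi(\cO)$ is horizontal and its projection to $Y$ is Zariski dense, then $\operatorname{tr.deg}_\C\C(\gamma)\ge\dim\mb A$.
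\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of $\C$-derivations of $\C(\gamma)$. The connection form gives a linear map $\Omega\colon\mathcal D\to\Lie\mb A\otimes\C(\gamma)$, with kernel $\mathcal D_0$ and image $\mf b$, say. It is enough to show that $\Omega$ is surjective. Flatness reads
\[
\xi\,\Omega(\eta)-\eta\,\Omega(\xi)-\Omega([\xi,\eta])=-[\Omega(\xi),\Omega(\eta)].
\]
Hence $\mf b$ is stable under $\mathcal D_0$, which therefore kills the entries of the reduced echelon basis of $\mf b$. As $\gamma$ is horizontal, the restrictions of the $\partial/\partial u_j$ lie in $\mathcal D_0\otimes K$. So these entries are constant, and $\mf b=\mf b_0\otimes\C(\gamma)$. The same formula now shows that $\mf b_0$ is a Lie subalgebra.

Let $\mb B$ be the smallest algebraic subgroup whose Lie algebra contains $\mf b_0$. The image in $\Pi/\mb B$ of the Zariski closure of $\gamma$ is horizontal and dominates $Y$. Thus a subgroup of finite index of the monodromy group lies in a conjugate of $\mb B$, and $\mb B=\mb A$. A Lie algebra and its algebraic hull have the same derived algebra, so $\mf b_0\supseteq\Lie[\mb A,\mb A]$. By our hypothesis $\mf b_0$ is then algebraic, and $\mf b_0=\Lie\mb A$.
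\end{proof}

The second lemma is a uniform statement of de Franchis type.

\begin{lemma}\label{rigid}
Let $\cE$ be a flat bundle of rank $h\ge2$ on $C$ whose monodromy is irreducible on every subgroup of finite index, and let $\cL\subseteq\cE$ be a line subbundle. Let $\Theta$ be a finite-dimensional space of rational sections of $\Omega_C^{\otimes\nu}$, and let $r\ge1$. Then there is $N_1$ with the following property.

Let $Y$ be a smooth irreducible curve, let $\theta\in\Theta\setminus\{0\}$, and let $x_1,\dots,x_N\colon Y\to C$ be distinct non-constant morphisms. If the pairs $x_l^*(\cE,\cL)$ are all isomorphic and the $x_l^*\theta$ span a space of dimension at most $r$, then $N\le N_1$.
\end{lemma}

\begin{proof}
Consider a curve $Y$ with a pull-back of $(\cE,\cL)$ by a non-constant map. In a local flat frame, $\cL$ defines a map $\Phi$ to $\mathbb{P}^{h-1}$ whose image spans. We first note:
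\begin{itemize}
\item[$(*)$] a rational vector field $\xi$ on $Y$ such that $d\Phi(\xi)$ is locally induced by some $X\in\mf{sl}_h(\C)$ is zero.
\end{itemize}
Indeed, a matrix having all the $\Phi(y)$ as eigenvectors is scalar, so $X$ is unique. By analytic continuation it commutes with the monodromy, hence $X=0$ and $\xi=0$.

Let $\vartheta\ne0$ be a rational section of $\Omega_Y^{\otimes\nu}$. Write locally $\vartheta=\eta^\nu$, and let $D$ be the derivation dual to $\eta$. After multiplication by a suitable common factor, the homogeneous coordinates of $\Phi$ form a basis of solutions of a unique operator
\[
D^h+q_2D^{h-2}+\dots+q_h .
\]
This operator determines $\Phi$ up to $\mathrm{PGL}_h(\C)$. If $\vartheta=g\,(dy)^\nu$, the chain rule shows that $g^{j/\nu}q_j$ is a polynomial in $g'/g$ and its derivatives, with coefficients in $\C(Y)$ independent of $\vartheta$, and with order and degree bounded in terms of $h$. In particular the functions $I_j(\vartheta)=q_j^\nu$ are rational on $Y$. They are not all constant. Otherwise the flow of $D$ would preserve the operator, and this would contradict $(*)$ on a cover where $\eta$ is rational.

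Apply this to $C$ and $\theta$, and choose $I=I_j$ with $I(\theta)$ non-constant. For general $Y$ and $\vartheta$, put
\[
\psi_\vartheta=\big(I_2(\vartheta),\dots,I_h(\vartheta),(dI(\vartheta))^\nu/\vartheta\big)\colon Y\dashrightarrow\mathbb{A}^h .
\]
Let $C'$ be the closure of $\psi_\theta(C)$. Since $\Theta$ has finite dimension, the degrees of $C'$ and of $\psi_\theta\colon C\dashrightarrow C'$ are bounded independently of $\theta$.

Now let $Y$ and the $x_l$ be as in the statement, and let $W$ be the span of the $x_l^*\theta$. We have $\psi_{x_l^*\theta}=\psi_\theta\circ x_l$. So each element of $W$ equals $x_l^*\theta$ for a bounded number of $l$, and all the $x_l^*\theta$ lie in
\[
\Sigma=\{\vartheta\in W\setminus\{0\}:\psi_\vartheta(Y)\subseteq C'\}.
\]
This set is defined by equations of bounded degree in at most $r$ variables. By B\'ezout's theorem it has a bounded number of isolated points. It remains to see that each $x_l^*\theta$ is isolated.

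If not, there is an analytic arc $\vartheta_t$ in $\Sigma$ with $\partial_t\vartheta_t\ne0$ at $t=0$ and with $I(\vartheta_0)$ non-constant. Near a general point of $Y$ we have $\psi_{\vartheta_t}=\psi_{\vartheta_0}\circ\varphi_t$ for an analytic family of local automorphisms $\varphi_t$ with $\varphi_0=\mathrm{id}$. The last coordinate gives $\vartheta_t=\varphi_t^*\vartheta_0$. By continuity in $t$, the other coordinates show that $\Phi$ and $\Phi\circ\varphi_t$ have the same operator with respect to $\varphi_t^*\eta_0$, where $\eta_0^\nu=\vartheta_0$. Hence they differ by an element of $\mathrm{PGL}_h(\C)$. The vector field
\[
\xi=\partial_t\varphi_t|_{t=0}=\frac{\partial_tI(\vartheta_t)|_{t=0}}{dI(\vartheta_0)}
\]
is rational, so it vanishes by $(*)$. But $\partial_t\vartheta_t|_{t=0}$ is the Lie derivative of $\vartheta_0$ along $\xi$, and we have a contradiction.
\end{proof}

\section{The main estimate}

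\begin{proposition}\label{estimate}
There is $N_0$, depending only on $\bH$ and $M$, with the following property. Let $x_1,\dots,x_N\in C(\cO)$ be distinct and non-constant, and suppose that the Zariski closure $Y\subseteq C^N$ of $x=(x_1,\dots,x_N)$ is smooth at $x(0)$. Let
\[
T_l\colon x_1^*\cH\to x_l^*\cH,\qquad T_l\colon x_1^*\cM\to x_l^*\cM\qquad(l=1,\dots,N)
\]
be horizontal isomorphisms, the second ones inducing the identity on $\Lambda$. Suppose that there are $t\in x_1^*\cH\otimes K$ and $m\in x_1^*\cM\otimes K$ such that
\[
T_lt\in F^0\cH\setminus\cH^\flat\quad\text{and}\quad T_lm\in F^0\cM\qquad\text{for all }l,
\]
and such that the image $a\in\Lambda\otimes K$ of $m$ is not in $\Lambda^\flat\otimes K$. Then $N\le N_0$.
\end{proposition}

The proof takes up this section. Put $e=\dim Y$ and $\rho=\operatorname{rank}\bH+\operatorname{rank}\bM$. We replace $Y$ by a finite \'etale cover of its smooth locus, to which $x$ lifts, so that the algebraic monodromy group $\mb A$ of $\bigoplus_lx_l^*(\bH\oplus\bM)$ is connected. There is an exact sequence
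\[
1\longrightarrow\mb U\longrightarrow\mb A\longrightarrow\mb S\longrightarrow1 .
\]
Here $\mb S$ is the monodromy group of $\bigoplus_lx_l^*(\bH\oplus\bV)$, which is semisimple and defined over $\Q$, and $\mb U$ is a vector group of tuples $u=(u_l)$ with $u_l\in\Hom(\Lambda,\bV_\C)$.

Let $\gamma=(\gamma_l)\in\Pi(\cO)$ be a horizontal frame above $x$. The matrices $\gamma_l^{-1}T_l\gamma_1$ are constant. So the coordinates of all the vectors $t_l=\gamma_l^{-1}T_lt$ and $m_l=\gamma_l^{-1}T_lm$ generate a field of transcendence degree at most $\rho$. Let $L$ be the algebraic closure of its compositum with $\C(Y)$. Choose $\gamma'\in\Pi(L)$ above the generic point of $Y$ and write $\gamma=\gamma'g$. Then $g$ lies in the closed subset $B\subseteq\mb A_L$ defined by
\begin{equation}\label{system}
g_lt_l\in F_l,\qquad g_lm_l\in F'_l\qquad(l=1,\dots,N),
\end{equation}
where $F_l$ and $F_l'$ are $F^0\cH$ and $F^0\cM$ read in the frame $\gamma_l'$. Lemma \ref{AS} gives $\dim\mb A\le e+\rho+\dim B$.

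The first set of conditions in \eqref{system} defines a subset of $\mb S_L$; call $\alpha$ its codimension. If $g$ and $ug$ are in $B$, with $u\in\mb U$, then $u_l(a)\in F'_l$ for all $l$. This means that $\phi_l(u_l(a))=0$, where $\phi_l$ is the non-zero linear form on $\bV\otimes L$ given by the projection to $\Lie G$. Let $\beta$ be the rank of the $N$ linear forms $u\mapsto\phi_l(u_l(a))$ on $\mb U_L$. Then $B$ has codimension at least $\alpha+\beta$, and so
\begin{equation}\label{count}
\alpha+\beta\le e+\rho .
\end{equation}
We are going to show that each of $\alpha$ and $\beta$ is at least $e$.

\subsection{The cycle}
The Lie algebra $\mf g$ of $\mb G$ is a subvariation of $\End\bH$, because $\mb G$ is normal in the generic Mumford--Tate group \cite[\S5]{And}. Each simple ideal $\mf h$ of $\mf g_\C$ is an irreducible complex variation. By \cite[Proposition 1.13]{Del87}, the Hodge filtration on an irreducible local system is unique up to a shift. For $\mf h$ and its pull-backs to $Y$ it is therefore unique, since the Killing form makes the Hodge numbers symmetric.

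Call $\mf h$ \emph{moving} if it is not purely of type $(0,0)$. In this case $F^0\mf h$ is a proper parabolic subalgebra, so $\cL=\det F^0\mf h$ is a highest weight line in an exterior power of $\mf h$. It generates an irreducible representation of $\mb G$ of dimension at least $2$. This gives a pair $(\cE_{\mf h},\cL_{\mf h})$ as in Lemma \ref{rigid}. Every non-zero ideal of $\mf g$ defined over $\Q$ contains a moving ideal, for otherwise its monodromy would preserve a lattice and a definite form, and would be finite.

Let $\mf s_l$ be the ideal of $\Lie\mb S$ which maps isomorphically to the $l$-th copy of $\mf g$. It is defined over $\Q$, and it is non-zero because $F^0\cH\ne\cH^\flat$. Choose a maximal set $J$ of indices such that the $\mf s_l$, $l\in J$, meet pairwise in $0$. Then $\mb S\to\mb G^J$ is surjective. By Lemma \ref{flat}, each condition $g_lt_l\in F_l$ defines a proper closed subset of $\mb G_L$. Therefore $\alpha\ge|J|$.

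For every $l$ there is $l'\in J$ with $\mf s_l\cap\mf s_{l'}\ne0$. Choose a simple ideal $\mf t_l$ in the complexification of this intersection whose image $\mf h_l$ in the $l$-th copy of $\mf g_\C$ is moving. The local system $\mf t_l$ on $Y$ is a pull-back under both $x_l$ and $x_{l'}$, and the two Hodge filtrations agree. Its period map is non-constant and factors locally through both maps, so $dx_l\wedge dx_{l'}=0$ on $Y$. Hence
\begin{equation}\label{alpha}
e\le|J|\le\alpha .
\end{equation}
Moreover, the pairs $x_l^*(\cE_{\mf h_l},\cL_{\mf h_l})$ depend, up to isomorphism, only on $\mf t_l$.

\subsection{The relation}
Specialize the coordinates of $a$ to complex numbers so as to obtain $b\in\Lambda_\C\setminus\Lambda^\flat$. The rank of a family of vectors depending linearly on $a$ cannot increase when we do this.

In cases (2) and (3) the system $\bV$ is constant, and the $\phi_l$ are one constant form $\phi$. The map $u\mapsto\phi(u_l(b))$ extends to a homomorphism $\mb A\to\mathbb{G}_{\mathrm a}$, which on the fundamental group is integration of $x_l^*\theta_b$. A linear combination of these homomorphisms which is trivial on $\mb U$ is trivial, because $\mb S$ is semisimple. Also, a logarithmic form without periods is zero. So the $x_l^*\theta_b$ span a space of dimension at most $\beta$. They generate the cotangent space of $Y$ at a general point, hence $\beta\ge e$.

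In case (1) we divide the indices into classes $\kappa$ according to the isomorphism class $\bV_\kappa$ of the irreducible system $x_l^*\bV_\C$. By uniqueness of the Hodge filtration, the elliptic schemes $x_l^*G$ in one class are isogenous. So the corresponding $dx_l$ are proportional, and there are at least $e$ classes. Let $W_\kappa\subseteq H^1(Y(\C),\bV_\kappa)$ be spanned by the $x_l^*[Q]$ with $l\in\kappa$ and $Q\in\Lambda$. Then
\[
\mb U=\bigoplus_\kappa\Hom(W_\kappa,\bV_\kappa).
\]
Indeed, $\mb U$ is an $\mb S$-submodule of the right-hand side. If it were proper, it would kill a non-zero class in some $W_\kappa$. That class would come from an extension of representations of $\mb S$, and would vanish. It follows that $\beta$ is the rank of the tensors $x_l^*[a]\otimes\phi_l$, whence
\[
\beta\ge\sum_\kappa\dim\langle x_l^*[b]:l\in\kappa\rangle .
\]
By \eqref{kummer} every term is positive. So $\beta\ge e$ and there are at most $\beta$ classes. By \eqref{kummer} again, the $x_l^*b$ with $l\in\kappa$, carried by isogenies to a single elliptic scheme, span a space of dimension at most $\beta$. Since $\theta_b$ is quadratic in $b$, the $x_l^*\theta_b$ with $l\in\kappa$ span a space of dimension at most $\beta^2$.

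\subsection{Conclusion}
From \eqref{count}, \eqref{alpha} and $\beta\ge e$ we get $|J|\le\rho$ and $\beta\le\rho$. There are at most $\rho\dim\mb G$ possibilities for $\mf t_l$, at most $\dim\mb G$ for $\mf h_l$ and, in case (1), at most $\rho$ for the class of $l$. So these data are the same for at least $N/(\rho\dim\mb G)^2$ indices. Restrict the corresponding maps $x_l$ to a curve in $Y$ on which they remain distinct and non-constant. Lemma \ref{rigid} applies, with $r=\rho^2$ and with $\Theta$ the span of all the $\theta_a$. As there are only finitely many pairs $(\cE_{\mf h},\cL_{\mf h})$, this bounds $N$ and proves Proposition \ref{estimate}.

\section{Reduction of the conjugates}\label{reduction}

Fix $N>N_0$. Let $v$ be a finite place of $k$, with residue field $\mathbb{F}_q$ of characteristic $p$. If $p$ is large, then $p>\max\{N,3\}$ is unramified in $k$, the curve $\overline C$ has a smooth projective model over $\cO_v$, and the complement $\cC$ of an \'etale divisor in this model is a model of $C$. Moreover $\cX$, $G$, the elements of $\Lambda$ and the \'etale map $z$ extend over $\cC$, with the same properties. In case (2) the sections extend to the projective model. In case (1) the minimal elliptic surface has good reduction, with singular fibers of the same types, and its $j$-invariant remains separable. We consider only such places. If $R\ne\Z$, we also take $p$ inert in $R$.

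\begin{lemma}\label{modp}
For $p$ large the following hold.
\begin{enumerate}
\item[(a)] In cases (2) and (3), if $Q\in\Lambda$ is primitive in $\Lambda/\Lambda_0$, then $\theta_Q$ is non-zero modulo $v$.
\item[(b)] In case (1), there are only finitely many points of $\cC(\overline{\mathbb{F}}_q)$ at which the reduction of some $Q\in\Lambda\setminus p\Lambda$ is tangent to the zero section.
\item[(c)] In case (1), for every $\bar x\in\overline C(\overline{\mathbb{F}}_q)$ there is $\gamma(\bar x)$ such that the reduction of any $Q\in p^j\Lambda\setminus p^{j+1}\Lambda$ meets the zero section at $\bar x$ with multiplicity $\ord_{\bar x}Q\le\gamma(\bar x)p^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a free $R$-submodule of finite index in $\Lambda/\Lambda_0$. The differentials attached to a basis are linearly independent over $\Qbar$, hence modulo $v$ for large $p$. Since $R/pR$ is a field, it embeds in $\mathbb{F}_q$ through its action on $\omega$. So $\theta$ is injective on $(\Lambda/\Lambda_0)\otimes\mathbb{F}_p$.

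(b) Let $E$ be the reduction of $G$, over $F=\mathbb{F}_q(C)$. The height pairing is preserved by reduction, and takes integer values on $\Lambda\times E(F)$. If $p$ does not divide the discriminant of $\Lambda$, it follows that $\Lambda\cap pE(F)=p\Lambda$.

Since $j(E)\notin F^p$, Voloch's Manin map \cite{Vol} is a homomorphism $\mu\colon E(F)\to F$ with kernel $pE(F)$. It is obtained by applying a homomorphism of algebraic groups to the first jet of a section (see also \cite{BV,UV}). In particular it extends continuously to the completions of $F$ and, outside a fixed finite set of points, $\mu(Q)$ vanishes wherever $Q$ is tangent to the zero section. For $Q\in\Lambda\setminus p\Lambda$ the function $\mu(Q)$ is non-zero and lies in a finite set. This proves (b).

(c) Let $F_{\bar x}$ be the completion at $\bar x$. The profinite group $E(F_{\bar x})$ has no $p$-torsion, as $j(E)$ is not a $p$-th power in $F_{\bar x}$. The map from $\Lambda\otimes\Z_p$ to its pro-$p$ part is injective modulo $p$, because of $\mu$, and is therefore injective. Let $h_0$ be the order of the Hasse invariant at $\bar x$, and let $\Lambda'$ be the subgroup of finite index of $\Lambda$ on which $\ord_{\bar x}>h_0$. By injectivity and compactness, $\ord_{\bar x}$ is bounded on $\Lambda'\setminus p\Lambda'$. On $\Lambda'$ the formal group law gives $\ord_{\bar x}(pQ)=p\ord_{\bar x}Q+h_0$, and the claim follows.
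\end{proof}

Fix three places $v_1,v_2,v_3$ for which Lemma \ref{modp} holds, with distinct residue characteristics $p_1,p_2,p_3$.

\begin{lemma}\label{spread}
For $j=1,2,3$, let $\Sigma_j$ be a finite set of geometric points of $\overline C$ modulo $v_j$. If $c$ satisfies a relation and $d=[k(c):k]$ is large enough, then for some $j$ there is a $k$-embedding $\Qbar\to\overline k_{v_j}$ under which $c$ reduces outside $\Sigma_j$.
\end{lemma}

\begin{proof}
Fix an embedding for each $j$, and suppose that all the conjugates of $c$ reduce into $\Sigma_j$ for every $j$. We bound $d$. Take $Q$ and $m$ as in \eqref{prim}, with $m$ minimal.

In cases (2) and (3), put $y=Q(c)$. It is an integral point of $G$ at each $v_j$. In case (3), a residue disc containing a zero or a pole of $Q$ therefore contains no conjugate of $c$. So on all the relevant discs $Q$ is given by an integral power series, and the conjugates of $y$ have at most $|\Sigma_j|$ reductions at $v_j$. Any two of them differ by a torsion point, and a torsion point reducing to zero at both $v_1$ and $v_2$ is zero. Thus $y$ has at most $|\Sigma_1||\Sigma_2|$ conjugates.

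By Lemma \ref{modp}(a), the reduction of $\theta_Q$ is a non-zero logarithmic form, so its zeros have order at most $\chi=\deg\Omega_{\overline C}+|\overline C\setminus C|$. By Weierstrass preparation, $Q$ takes each value at most $\chi+1$ times on a residue disc. Hence $d\le(\chi+1)|\Sigma_1|^2|\Sigma_2|$.

In case (1), $Q(c)$ has order $m$. The height of $c$ is bounded by Silverman's specialization theorem \cite{Sil}. For elliptic curves of bounded height over fields of degree $d$, David's estimate \cite{Dav} bounds the order of a rational torsion point by a constant times $d^2$. So $m\ll d^2$. On the other hand, the conjugates of $c$ are zeros of $mQ$, and the residue disc of $\bar x$ contains $\ord_{\bar x}(mQ)$ such zeros, counted with multiplicity. By Lemma \ref{modp}(c), we get $d\ll p_j^{\ord_{p_j}m}$ for each $j$. Therefore $d^3\ll m\ll d^2$.
\end{proof}

We now look at a single place $v$. Put $r=p^{-1/p^4}$, and let $D$ be the affinoid of points of $C$ that reduce into $\cC$. Let $\mathrm{Fr}$ be the $q$-power Frobenius. For $\epsilon\in\{0,1\}$ define
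\[
A_\epsilon=\big\{(x_1,\dots,x_N)\in D^N:\ \bar x_{l+1}=\mathrm{Fr}^\epsilon(\bar x_l),\ \ |z(x_{l+1})-z(x_l)^{q^\epsilon}|\le r\ \text{ for all }l<N\big\}.
\]
Since $z$ is \'etale, $A_\epsilon$ is an affinoid, isomorphic to the product of $D$ and $N-1$ closed discs.

\begin{lemma}\label{tuple}
There is a finite set $\Sigma_v\subseteq\overline C(\overline{\mathbb{F}}_q)$ with the following property. If $x\in C(\overline k_v)$ satisfies a relation and $\bar x\notin\Sigma_v$, then there are $\epsilon\in\{0,1\}$ and $\sigma\in\Gal(\overline k_v/k_v)$ inducing $\mathrm{Fr}^\epsilon$ such that $(x,\sigma x,\dots,\sigma^{N-1}x)$ lies in $A_\epsilon$ and has distinct coordinates.
\end{lemma}

\begin{proof}
We put in $\Sigma_v$ the points outside $\cC$ and the points of degree at most $N$ over $\mathbb{F}_q$. In cases (2) and (3) we add the zeros of the finitely many non-zero reductions of forms $\theta_Q$. In case (1) we add the supersingular points, the zeros of the Kodaira--Spencer map and the points of Lemma \ref{modp}(b).

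Put $W=W(\overline{\mathbb{F}}_q)$. Let $G_1=\Gm$ in case (1), and $G_1=G$ otherwise. We claim that there is an isomorphism over $W$ from the residue disc of $x$ to a residue disc of $G_1$, such that the image $y$ of $x$ has a non-zero multiple in $G_1(W)$. Take $Q$ as in \eqref{prim}. In cases (2) and (3) the map $Q$ itself will do.

In case (1), write the order of $Q(\bar x)$ as $m'p^j$ with $p\nmid m'$. Over the disc, the formal group of $G$ is isomorphic to $\widehat{\mathbb{G}}_{\mathrm m}$, so $m'p^jQ$ defines a function $w$, and $w(x)$ is a root of unity. If $j=0$, then $w$ is a coordinate by the choice of $\Sigma_v$. If $j>0$, let $\mathsf q$ be the Serre--Tate parameter, which is a coordinate on the disc. By its definition \cite[\S2]{Katz}, $w$ is the product of a $p$-th power and of $\mathsf q^b$ with $b\in\Z_p^\times$. So $w$ is again a coordinate, and the claim is proved.

Let $\widehat G_1$ be the formal group of $G_1$, and let $I_1$ be the subgroup of the inertia group which fixes $\widehat G_1[p]$. It has index at most $p^4$ in the inertia group and is normal in $\Gal(\overline k_v/k_v)$. Every element of the maximal ideal fixed by $I_1$ has absolute value at most $r$. If $I_1$ fixes $x$, we can therefore take $\epsilon=1$ and any lift $\sigma$ of $\mathrm{Fr}$; the coordinates already have distinct reductions.

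Otherwise take $\sigma\in I_1$ with $\sigma y\ne y$. Then $(\sigma-1)y$ lies in $\widehat G_1[p^\infty]$. On this group $\sigma\equiv1$ modulo $p$ and, as $p$ is odd, $1+\sigma+\dots+\sigma^{p-1}$ is $p$ times an automorphism. So replacing $\sigma$ by $\sigma^p$ divides the order of $(\sigma-1)y$ by $p$. We may thus suppose that $\zeta=(\sigma-1)y$ has order $p$. Then $\sigma^ly=y+l\zeta$. These points are distinct for $0\le l<N$, because $N<p$, and their mutual distances are at most $r$. An isomorphism of residue discs is an isometry, so we can take $\epsilon=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first recall how Galois conjugation acts on our two classes. Let $v$ be one of the places of Section \ref{reduction}. The bundles $\cH$ and $\cM$ underlie convergent $F$-isocrystals on the special fiber of $\cC$. For $\cH$ this is \cite[\S3]{Ogus}. For $\cM$ one takes the Dieudonn\'e crystal of the $p$-divisible group of $M$, see \cite{ABV,AB}. We include the Tate twist in the Frobenius of $\cH$, and normalize that of $\cM$ to be trivial on $\Lambda$. Consequently there are rigid analytic horizontal isomorphisms
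\[
T_l\colon x_1^*\cH\to x_l^*\cH,\qquad T_l\colon x_1^*\cM\to x_l^*\cM
\]
on $A_\epsilon$, the second ones inducing the identity on $\Lambda$. At a point of $A_\epsilon$ they are described as follows. The isomorphism of Berthelot and Ogus \cite{BO} identifies each fiber with a scalar extension of the crystalline realization of the reduction. Two consecutive crystalline realizations are equal if $\epsilon=0$, and are identified by the relative Frobenius if $\epsilon=1$.

\begin{lemma}\label{transport}
Suppose that $\sigma$ induces $\mathrm{Fr}^\epsilon$ and that $(x,\sigma x,\dots,\sigma^{N-1}x)\in A_\epsilon$. If $t$ is the de Rham realization of a cycle class or the class of a relation at $x$, then $T_lt=\sigma^{l-1}t$.
\end{lemma}

\begin{proof}
The class $t$ lies in the rational crystalline realization of the reduction, before extension of scalars, and is fixed by the crystalline Frobenius. For a relation this is functoriality. For a cycle class it follows from the crystalline comparison theorem \cite{Fal}, because $t$ corresponds to a $p$-adic \'etale class fixed by an open subgroup of the Galois group. For Hodge classes on abelian varieties this correspondence is the theorem of Blasius \cite{Bla}.

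The isomorphism of \cite{BO} commutes with base change by $\sigma$. On the crystalline realization this base change is the identity if $\epsilon=0$. If $\epsilon=1$, its composite with the relative Frobenius is a power of the crystalline Frobenius. In both cases $t$ is transported to $\sigma t$, and we iterate.
\end{proof}

Suppose now that infinitely many exceptional points satisfy a relation. By Lemma \ref{degree} their degrees are unbounded. Apply Lemma \ref{spread} with the sets $\Sigma_{v_j}$ of Lemma \ref{tuple}. We obtain a place $v$, a value of $\epsilon$ and an infinite set $\Xi$ of points $(x,\sigma x,\dots,\sigma^{N-1}x)\in A_\epsilon$ with distinct coordinates, coming from pairwise non-conjugate points $c$.

We extend scalars to $\C_p$. The ring of functions on $A_\epsilon$ is noetherian. After passing to an infinite subset, we may suppose that the Zariski closure $Z$ of $\Xi$ in $A_\epsilon$ is irreducible. The $N$ projections $x_l\colon Z\to C$ are distinct and non-constant.

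At each point of $Z$ consider the spaces
\[
\mathcal N=\bigcap_lT_l^{-1}(F^0\cH),\qquad\mathcal N'=\bigcap_lT_l^{-1}(F^0\cM).
\]
Take a point of $\Xi$, and let $t$ be the de Rham realization of a cycle class with infinite orbit. By Lemma \ref{flat}, $t\in F^0\cH\setminus\cH^\flat$. Both bundles are defined over $k$, so the same holds for the conjugates of $t$. By Lemma \ref{transport}, $\mathcal N$ is contained in none of the $T_l^{-1}(\cH^\flat)$ at this point. In the same way, the class of the relation shows that the image of $\mathcal N'$ in $\Lambda\otimes\C_p$ is not contained in $\Lambda^\flat$.

The dimensions of all these spaces and of their intersections take their generic values on a dense open subset of $Z$, which meets $\Xi$. So the same assertions hold over the fraction field of $\cO(Z)$. A vector space over this field is not a finite union of proper subspaces. Hence there are vectors $t$ and $m$ over this field which satisfy the conditions of Proposition \ref{estimate}.

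Let $Y$ be the algebraic Zariski closure of $Z$ in $C^N$. Choose a point of $Z$ at which both $Z$ and $Y$ are smooth. The completed local ring of $Z$ at this point is $\C_p[[u_1,\dots,u_s]]$, and it contains $\cO(Z)$. Finally, choose a field isomorphism $\C_p\cong\C$ over $k$. All the hypotheses of Proposition \ref{estimate} now hold, so $N\le N_0$. This contradicts the choice of $N$ and proves Theorem \ref{main}.

\section{Proof of Theorem \ref{scheme} and of the corollaries}

We use Theorem 1.1 of \cite{BC20}: a generating section of an abelian scheme over a curve over $\Qbar$ has finite intersection with the union of the flat subgroup schemes of codimension at least $2$. We also use the main result of \cite{BKS}: a curve in a semiabelian variety over $\Qbar$ which lies in no proper algebraic subgroup has finite intersection with the union of the algebraic subgroups of codimension at least $2$.

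\begin{proof}[Proof of Theorem \ref{scheme}]
Consider the finite list formed by $\Gm$ and the simple isogeny factors of the abelian quotient of the geometric generic fiber of $\cG$. After replacing $C$ by a finite cover of an open subset, each $B$ in the list, and every homomorphism from $\cG$ to $B$, is defined over $C$. We may also suppose that the isotrivial elliptic factors are constant.

A proper algebraic subgroup of the generic fiber is killed by a non-zero homomorphism $\chi$ to some $B$. So every flat subgroup scheme of positive codimension lies in some $\ker\chi$. If $\dim B\ge2$, then $\chi$ factors through the abelian quotient, where its kernel is flat of codimension at least $2$. By \cite{BC20}, these $\chi$ account for finitely many points. If $\dim B=1$, the map $\chi\mapsto\chi(P)$ identifies $\Hom(\cG,B)$ with a torsion-free $\End(B)$-module of sections, because $P$ is generating. We apply Theorem \ref{main} to a basis of a free submodule of finite index.
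\end{proof}

\begin{proof}[Proof of Corollary \ref{corAg}]
The case $S'=S$ follows from \cite{BKS}. For the others, pass to a finite cover of an open subset of $C$ which carries an abelian scheme $\cA$. At a point $c$ mapping into $S'\ne S$, the Mumford--Tate group $\mb M_c$ of $\cA_c$ is a proper subgroup of the generic one, $\mb M$. By Theorem \ref{scheme}, it suffices to show that $c$ is exceptional for the fourth fibered power of $\cA$.

The trace form on $\End H^1(\cA_c,\Q)$ is non-degenerate on $\Lie\mb M_c$, and the orthogonal projector onto $\Lie\mb M_c$ is a Hodge class on $\cA_c^4$. Suppose that its monodromy orbit is finite. By the theorem of the fixed part it is then a Hodge class on all fibers, so $\mb M$ normalizes $\mb M_c$. The homomorphisms defining the Hodge structures of the fibers are conjugate under $\mb M(\mathbb{R})$. So they all factor through $\mb M_c$, and $\mb M_c=\mb M$, a contradiction.
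\end{proof}

\begin{proof}[Proof of Corollary \ref{corPink}]
By Theorem \ref{main}, applied to the $u_j$, we may discard the points which are exceptional for $\cA\times_C\cA$. After a finite base change, every endomorphism of each remaining fiber extends to $\cA$. Hence $P(c)$ is killed by a non-zero homomorphism from $\cA$ to one of its simple factors $B$. If $\dim B\ge2$ we conclude by \cite{BC20}. If $B$ is an isotrivial elliptic scheme we conclude by \cite{BKS}, applied to a product of a power of $B$ and $\Gm^m$. If $B$ is a non-isotrivial elliptic scheme, we have a relation among independent sections of $B$ and a relation among the $u_j$ at the same point. By Theorem 1.2 of \cite{BC17}, this happens only finitely often.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

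\bibitem{ABV} F. Andreatta and L. Barbieri-Viale, \emph{Crystalline realizations of 1-motives}, Math. Ann. 331 (2005).

\bibitem{AB} F. Andreatta and A. Bertapelle, \emph{Universal extension crystals of 1-motives and applications}, J. Pure Appl. Algebra 215 (2011).

\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem{Bar} F. Barroero, \emph{CM relations in fibered powers of elliptic families}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{BC17} F. Barroero and L. Capuano, \emph{Unlikely intersections in products of families of elliptic curves and the multiplicative group}, Q. J. Math. 68 (2017).

\bibitem{BC20} F. Barroero and L. Capuano, \emph{Unlikely intersections in families of abelian varieties and the polynomial Pell equation}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem{BKS} F. Barroero, L. K\"uhne and H. Schmidt, \emph{Unlikely intersections of curves with algebraic subgroups in semiabelian varieties}, Selecta Math. 29 (2023).

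\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

\bibitem{Bla} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{Box} J. Boxall, \emph{Sous-vari\'et\'es alg\'ebriques de vari\'et\'es semi-ab\'eliennes sur un corps fini}, in: Number theory (Paris, 1992--1993), London Math. Soc. Lecture Note Ser. 215, 1995.

\bibitem{BP} A. Buium and B. Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, II: local results}, Compos. Math. 145 (2009).

\bibitem{BV} A. Buium and J. F. Voloch, \emph{Reduction of the Manin map modulo $p$}, J. Reine Angew. Math. 460 (1995).

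\bibitem{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013).

\bibitem{Dav} S. David, \emph{Points de petite hauteur sur les courbes elliptiques}, J. Number Theory 64 (1997).

\bibitem{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Del74} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in: Lecture Notes in Math. 900, 1982.

\bibitem{Del87} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67, 1987.

\bibitem{DP} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

\bibitem{DS} N. Dogra and A. Saha, \emph{Arithmetic jet spaces and the unramified Zilber--Pink conjecture for subvarieties of abelian varieties}, arXiv:2610.17325.

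\bibitem{Fal} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Fer} L. Ferrigno, \emph{Unlikely intersections with CM abelian varieties in a family and explicit bounds for canonical heights under endomorphisms}, arXiv:2601.05919.

\bibitem{Hru} E. Hrushovski, \emph{The Manin--Mumford conjecture and the model theory of difference fields}, Ann. Pure Appl. Logic 112 (2001).

\bibitem{Katz} N. Katz, \emph{Serre--Tate local moduli}, in: Lecture Notes in Math. 868, 1981.

\bibitem{Kli} B. Klingler, \emph{Hodge loci and atypical intersections: conjectures}, arXiv:1711.09387.

\bibitem{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem{Man} Yu. I. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).

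\bibitem{MP} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem{Mau} G. Maurin, \emph{Courbes alg\'ebriques et \'equations multiplicatives}, Math. Ann. 341 (2008).

\bibitem{Ogus} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. 51 (1984).

\bibitem{Semi} \emph{On the Zilber--Pink conjecture for complex semiabelian varieties}, preprint, arXiv:2612.22379.

\bibitem{OAI} OpenAI, \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}, preprint, 2026, github.com/openai/math.

\bibitem{Pap} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem{PT17} J. Pila and J. Tsimerman, \emph{Multiplicative relations among singular moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

\bibitem{PT22} J. Pila and J. Tsimerman, \emph{Independence of CM points in elliptic curves}, J. Eur. Math. Soc. 24 (2022).

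\bibitem{Pink} R. Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem{Sil} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem{UV} D. Ulmer and J. F. Voloch, \emph{New unlikely intersections on elliptic surfaces}, preprint, 2025.

\bibitem{Vol} J. F. Voloch, \emph{Explicit $p$-descent for elliptic curves in characteristic $p$}, Compositio Math. 74 (1990).

\end{thebibliography}

\end{document}
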